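\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,algorithm,algpseudocode,float}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jb}{\mathbf{j}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Tht}{\widetilde{\Theta}}
\DeclareMathOperator{\polylog}{polylog}

\title{An Optimal Multipass Algorithm for Subgraph Counting in the Stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine, up to polylogarithmic factors, the space needed to approximately
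count copies of a fixed connected graph $H$ in a constant number of passes over
an edge stream. For a graph with $n$ vertices, $m$ edges and at least $T$
copies, the answer is given by an explicit linear program that routes flow
between two edges of $H$. Our algorithm works for every $H$ and allows
deletions. The matching lower bound holds for labelled copies of every $H$ (that
is, for the size of every connected join of binary relations), and for ordinary
copies whenever $H$ is a core. For $k$-cliques, and for $k$-cycles with $k$ odd,
the complexity in terms of $m$ and $T$ is
\[
\Tht\left(\min\left\{m,\ \frac{m^{(k+1)/4}}{\sqrt T},\ \frac{m^{k/2}}{T}\right\}\right).
\]
For every $k\ge4$ this improves polynomially on both the upper and the lower
bound of Bera and Chakrabarti (STACS 2017). The algorithm is classical, but its
analysis uses strong subadditivity of quantum entropy.
\end{abstract}

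\section{Introduction}
Subgraph counting is the oldest problem in graph streaming~\cite{BKS02}. For
triangles it is now well understood. Jayaram and Kallaugher~\cite{JK21} gave a
one-pass algorithm that matches the lower bounds of~\cite{BOV13,KP17}, in terms
of the largest numbers of triangles on an edge and on a vertex. With a constant
number of passes no such parameters are needed, and the complexity is
$\Tht(\min\{m/\sqrt T,m^{3/2}/T\})$~\cite{MVV16,CJ17,BC17}.

The triangle is only the first case of the question, which is how the space
depends on the pattern being counted. In this paper we answer that question for
multipass algorithms.

\paragraph{Graph Streaming.}
The pattern $H=(V,E)$ is a fixed connected graph with $V=[k]$ and at least two
edges. Constants may depend on $H$, and logarithms are base $2$. The input is a
simple graph $G$ on $[n]$ with at most $m$ edges, which arrive in an arbitrary
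order. In a \emph{turnstile} stream edges may also be deleted, and $G$ is the
final graph. As usual, the algorithm is given $n$, $m$, and a target lower bound
$T$ on the count.

There are two standard things to count. An \emph{ordinary copy} is a subgraph of
$G$ isomorphic to $H$. If the name of each vertex of $G$ includes a label from
$V$, a \emph{labelled copy} is a choice of one vertex $j_v$ of each label $v$
such that $j_uj_v$ is an edge for all $uv\in E$. Counting labelled copies is the
problem of finding the size of a join with one binary relation per edge of $H$.
The graph $H$ is a \emph{core} if every homomorphism from $H$ to itself is an
automorphism. Cliques and odd cycles are cores, as are almost all graphs.

\paragraph{Subgraph Counting in Graph Streams.}
The best general multipass bound is $\Ot(m^{\rho}/T)$, where $\rho$ is the
fractional edge cover number of $H$~\cite{AKK19,FP22}. For $k$-cliques and odd
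$k$-cycles this is the $\Ot(m^{k/2}/T)$ bound of Bera and
Chakrabarti~\cite{BC17}, who also proved a lower bound of
$\Omega(\min\{m^{k/2}/T,\,m/T^{1/(k-1)}\})$. For example, on graphs with $m$
four-cliques the lower bound is $m^{2/3}$, and no sublinear algorithm was known.
Progress since then has come one pattern at a time. Most recently, L\"uderssen,
Neumann and Peng~\cite{LNP26} showed that $\Ot(m/\sqrt T)$ space suffices for
ordinary four-cycles.

\paragraph{Flows in the Pattern.}
A \emph{cell} is a vertex or an edge of $H$, viewed as a set of one or two
vertices. For distinct $e,e'\in E$, an \emph{$(e,e')$-path} is a path in $H$
from a vertex of $e$ to a vertex of $e'$. It may consist of a single vertex. An
\emph{$(e,e')$-flow} $f$ gives each such path $P$ a weight $f_P\ge0$. Its
\emph{value} and its \emph{load} on a cell $c$ are
\[
|f|=\sum_P f_P,\qquad f(c)=\sum_{P:\,P\cap c\ne\emptyset}f_P .
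\]
Note that a path loads every edge it touches, whether or not it uses that edge.
Define $\log\Phi_H(n,m,T)$ to be the maximum of $|f|$ over all distinct
$e,e'\in E$, all $(e,e')$-flows $f$, and all $x\in\R_{\ge0}^V$ with
\begin{equation}\label{eq:lp}
\sum_{v}x_v\ge\log T,\qquad
x_v+f(v)\le\log n\ \ (v\in V),\qquad
x_u+x_v+f(uv)\le\log m\ \ (uv\in E).
\end{equation}
Let $T_{\max}(n,m)$ be the largest $T$ for which \eqref{eq:lp} is feasible. No
graph has more than $O(T_{\max})$ copies of $H$~\cite{AGM13}.

\paragraph{Our Algorithm.}
We show that $\Phi_H$ is the space complexity of the problem.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
Let $N$ be the number of ordinary copies, or the number of labelled copies, of
$H$ in $G$. For $\varepsilon\in(0,1/2]$ and $1\le T\le T_{\max}(n,m)$, there is
an $|E|$-pass turnstile algorithm that uses
\[
\Phi_H(n,m,T)\cdot(\varepsilon^{-1}\log n)^{O(1)}
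\]
bits and returns $\widehat N$ with the following guarantee. With probability at
least $2/3$, $\widehat N\le(1+\varepsilon)N$, and if $N\ge T$ then also
$\widehat N\ge(1-\varepsilon)N$.
\end{restatable}

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
There is a constant $C$ such that, for $n,m\ge C$ and
$1\le T\le T_{\max}(n,m)/C$, every $p$-pass insertion-only algorithm that
distinguishes $0$ from at least $T$ labelled copies of $H$ with probability
$2/3$ uses $\Omega(\Phi_H(n,m,T)/p)$ bits. If $H$ is a core, the same holds for
ordinary copies.
\end{restatable}

\begin{restatable}{corollary}{corclique}\label{cor:clique}
Let $k\ge3$ and $1\le T\le m^{k/2}$. If $H=K_k$ and $n\ge\sqrt m$, or if $H=C_k$
with $k$ odd and $n\ge m$, then
\[
\Phi_H(n,m,T)=\min\left\{m,\ m^{(k+1)/4}/\sqrt T,\ m^{k/2}/T\right\}.
\]
\end{restatable}

So a polynomial saving over storing the graph becomes possible at
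$T=m^{(k-3)/2}$, where earlier algorithms needed $T$ to exceed $m^{(k-2)/2}$. In
the four-clique example the answer is $m^{3/4}$. Figure~\ref{fig:bounds}
summarizes the comparison.

Our space bounds include all working memory. The time per update is
quasipolynomial in general. For cliques, three passes and polynomial time
suffice (Remark~\ref{rem:clique}). For ordinary copies of a non-core,
Theorem~\ref{thm:upper} applies but need not be tight, as the
algorithm of~\cite{LNP26} shows for four-cycles.

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}
\hline
Paper & Space & Pattern\\
\hline\hline
\cite{MVV16,CJ17,BC17} & $\Tht(\min\{m/\sqrt T,\,m^{3/2}/T\})$ & Triangle\\
\cite{BC17} & $\Ot(m^{k/2}/T)$ & Cliques, odd cycles\\
\cite{BC17} & $\Omega(\min\{m^{k/2}/T,\,m/T^{1/(k-1)}\})$ & Cliques, odd cycles\\
\cite{AKK19,FP22} & $\Ot(m^\rho/T)$ & Any\\
\hline
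This work & $\Tht(\min\{m,\,m^{(k+1)/4}/\sqrt T,\,m^{k/2}/T\})$ & Cliques, odd cycles\\
This work & $\Tht(\Phi_H(n,m,T))$ & Any core, any labelled\\
\hline
\end{tabular}
\caption{Space bounds for a constant number of passes and constant
$\varepsilon$. Tildes hide factors of $\polylog n$.}
\label{fig:bounds}
\end{figure}

The main step is an algorithm for \emph{exact} counting. A \emph{join instance}
consists of domains $D_v\subseteq[n]$, given in advance by membership tests, and
relations $R_{uv}\subseteq D_u\times D_v$ for $uv\in E$, given as a turnstile
stream. Its \emph{size} is the number of $j\in\prod_vD_v$ with $j_e\in R_e$ for
all $e\in E$. Given a bound $M_c\ge1$ for each cell, let $\log\Phi(M)$ be the
largest value of a flow between two distinct edges with $f(c)\le\log M_c$ for
all $c$.

\begin{restatable}{theorem}{thmexact}\label{thm:exact}
There is a deterministic $|E|$-pass algorithm using $\Phi(M)\polylog n$ bits
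that either returns the exact size of a join instance, or correctly reports that
one of the bounds $|D_v|\le M_v$, $|R_e|\le M_e$ fails.
\end{restatable}

This is also optimal, even for randomized algorithms that only test whether the
join is empty (Section~\ref{sec:lower}).

\paragraph{Other Related Work.}
One-pass linear sketches for general patterns in bounded-degree graphs were
characterized in~\cite{KKP18}. Our notion of flow is that of Marx~\cite{Mar13},
who proved for hypergraphs that small flows give separators of small submodular
cost, losing a constant factor. Here that factor would appear in the exponent,
so we prove a lossless version for graphs. Our lower bound follows the idea of
his embeddings. Entropy inequalities also drive the join algorithms
of~\cite{ANS17}. The link between entanglement entropy and low-rank
decompositions of tensor powers comes from Christandl, Vrana and
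Zuiddam~\cite{CVZ18}. Sampling vertices at several rates appears
in~\cite{KP17,LNP26}, and our estimator is a nested form of precision
sampling~\cite{AKO11}.

\section{Overview of the Algorithm}
The program \eqref{eq:lp} describes a hard instance. Alice controls the edges of
$G$ that play the role of $e$, and Bob those that play the role of $e'$. Each
path $P$ carries $f_P$ bits of an index from one to the other, so a copy of $H$
exists exactly when they hold a common index. Blowing up each vertex $v$ by a
factor of $2^{x_v}$ turns one copy into $T$.

The algorithm undoes these two steps. To undo the blow-up, it samples the
candidates for $v$ at rate about $2^{-x_v}$, for every integer vector $x$ with
$\sum_v x_v\ge\log T-1$. We show that the count can be estimated from those
samples in which few copies survive. These copies can be listed using exact
counts. It remains to count exactly, in space matching the largest flow.

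For this we store every relation that fits in memory. The count is then a known
multilinear form $\psi$ in the indicator vectors of the remaining ``big''
relations. If $\psi$ is close to having low rank in one of its arguments, a
short sketch of that argument lets us eliminate it. We therefore need to find
\emph{one} big edge that is weakly connected to \emph{all} the others.

What we know is that every \emph{pair} of big edges has a small flow. We first
show that every pair is then split by a vertex separator of small Shannon
entropy. If the entropy of a separator were a submodular function of the cut, we
could uncross these separators and isolate one edge. But it is not, since a
distribution on tuples may correlate distant vertices. Instead we view $\psi$ as
a quantum state. Its entanglement entropy is submodular, and we show that it
obeys the same flow bound.

\section{The Exact Counting Algorithm}
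We may assume $M_c\le n^2$ for all $c$, so that $\Phi(M)\le n^2$. Let $D$ be the
least power of two with $D\ge\Phi(M)$, and put $s=\log D$ and $\delta=1/(1+s)$.
Call an edge $e$ \emph{big} if $M_e>D$ and \emph{small} otherwise, and let $\cB$
be the set of big edges. The vertices and the small edges are the \emph{known}
cells.

\subsection{Description of the Algorithm}
We check the domain sizes before reading the stream. If there are small edges,
we spend one pass checking the sizes of their relations and storing them. This
takes $O(D\log n)$ bits even with deletions, because a set of at most $D$
elements of a prime field of order greater than $2n^2$ can be recovered from its
size and first $D$ power sums.

For $Q\subseteq\cB$, a \emph{network tensor with legs $Q$} is an element of
$\bigotimes_{e\in Q}\R^{n^2}$ of the form
\begin{equation}\label{eq:net}
\psi=\sum_{j\in\prod_vD_v}\ \bigotimes_{e\in E}\phi_e(j_e),
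\end{equation}
where $\phi_e$ maps $[n]^2$ to $\R^{n^2}$ for $e\in Q$, maps $[n]^2$ to $\R$ for
$e\notin Q$, and is the indicator of $R_e$ when $e$ is small. Applying a matrix
to one leg, or contracting one leg with a vector, gives another network tensor.

Let $a_e\in\{0,1\}^{n^2}$ be the indicator vector of $R_e$. Let $\psi^*$ be the
network tensor with legs $\cB$ in which $\phi_e(y)$ is the $y$th standard basis
vector for every big $e$. The size of the join is
$\langle\psi^*,\bigotimes_{e\in\cB}a_e\rangle$. We compute it by rounding
$\textsc{Contract}(\psi^*,\cB)$ to the nearest integer. Here $L$ is a large
constant times $\log^2n$, and $e_i,W_i,\Gamma_i$ are supplied by
Lemma~\ref{lem:step} below. Each $\Gamma_i$ has $O(D\log n)$ rows.

\begin{algorithm}[H]
\caption{Exact Counting Algorithm}\label{alg:exact}
\begin{algorithmic}[1]
\Procedure{Contract}{$\psi,Q$}
\State \textbf{if} $Q=\emptyset$ \textbf{then return} the scalar $\psi$
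\State $\psi_1\gets\psi$
\For{$i=1,\dots,L$}
\State Find $e_i\in Q$, $W_i$, $\Gamma_i$ for $\psi_i$
\State $\psi_{i+1}\gets\psi_i$ with $I-W_i\Gamma_i^\top\Gamma_i$ applied to leg $e_i$
\EndFor
\State In one pass, compute $z_i=\Gamma_iW_i^\top a_{e_i}$ for all $i\le L$
\State $\psi_i'\gets\psi_i$ with leg $e_i$ contracted with $\Gamma_i^\top z_i$, for all $i\le L$
\State \textbf{return} $\sum_{i\le L}\textsc{Contract}(\psi_i',Q\setminus\{e_i\})$, running the calls in parallel
\EndProcedure
\end{algorithmic}
\end{algorithm}

The tensors and matrices are never stored. Their entries are recomputed when
needed.

\subsection{From Flows to Separators}
A \emph{polymatroid} is a monotone submodular function $g:2^V\to\R$ with
$g(\emptyset)=0$. An example is the entropy $g(S)$ of the restriction $j_S$ of a
random tuple $j$. Write $g(X\mid Y)=g(X\cup Y)-g(Y)$, and $b(X)=\sum_{v\in X}b_v$
for a vector $b$.

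\begin{lemma}\label{lem:local}
Let $g$ be a polymatroid and let $Y,Z\subseteq V$ be disjoint ordered sets. Put
$b_v=g(v\mid Y_{<v})$ for $v\in Y$ and $b_v=g(v\mid Z_{<v})$ for $v\in Z$, where
the subscript denotes the predecessors of $v$. For any set $\cE$ of cells
contained in $Y\cup Z$,
\[
\sum_{c\in\cE}\big(b(c)-g(c)\big)\le g(Y)+g(Z)-g(Y\cup Z).
\]
\end{lemma}
\begin{proof}
By submodularity $b(X)\le g(X)$ whenever $X\subseteq Y$ or $X\subseteq Z$. So we
need only consider edges between $Y$ and $Z$. Fix $v\in Z$ and let
$U=\{u\in Y:uv\in\cE\}$. If $U\ne\emptyset$, then
\begin{align*}
\sum_{u\in U}g(uv)&\ge|U|\,g(v)+g(U\mid v)=(|U|-1)g(v)+g(U)+g(v\mid U)\\
&\ge(|U|-1)b_v+b(U)+g(v\mid Y\cup Z_{<v}).
\end{align*}
Hence $\sum_{u\in U}(b_u+b_v-g(uv))\le b_v-g(v\mid Y\cup Z_{<v})$. This also
holds for $U=\emptyset$, as the right side is nonnegative. Summed over $v\in Z$,
the right side is $g(Z)-g(Z\mid Y)$.
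\end{proof}

\begin{lemma}\label{lem:interval}
Give each cell a weight $w_c\ge0$, and let $w(v)=\sum_{c\ni v}w_c$. Suppose each
vertex $v$ has a half-open interval $I_v$ of length $w(v)$, with
$|I_u\cap I_v|\ge w_{uv}$ for all $uv\in E$. Let $S_\theta=\{v:\theta\in I_v\}$.
Then every polymatroid $g$ satisfies
\[
\int_\R g(S_\theta)\,d\theta\le\sum_cw_c\,g(c).
\]
\end{lemma}
\begin{proof}
For each cell choose an interval $J_c\subseteq\bigcap_{v\in c}I_v$ of length
$w_c$. Let $\cE_\theta=\{c:\theta\in J_c\}$, so that these cells lie in
$S_\theta$. Define
\[
\sigma_v(\theta)=\sum_{c\ni v}|J_c\cap(-\infty,\theta)|-|I_v\cap(-\infty,\theta)|,
\]
which is zero for $\theta\notin I_v$. For $z\in\R_{\ge0}^V$ let
$\hat g(z)=\int_0^\infty g(\{v:z_v>y\})\,dy$ be the Lov\'asz extension of $g$.
Consider the potential
\[
\Psi(\theta)=\hat g(\sigma^+(\theta))-\hat g(\sigma^-(\theta)),
\]
where $\sigma^+,\sigma^-\ge0$ are the positive and negative parts of $\sigma$.
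It is continuous and piecewise linear, and vanishes for large $|\theta|$.

Split $\R$ into finitely many intervals on which $S_\theta$, $\cE_\theta$, and
the signs and relative order of the $\sigma_v$ are constant. On one of them, let
$Y=\{v\in S_\theta:\sigma_v\ge0\}$ and $Z=S_\theta\setminus Y$, each in
nonincreasing order of $|\sigma_v|$. With $b$ as in Lemma~\ref{lem:local}, we
have $\Psi=\sum_{v\in S_\theta}b_v\sigma_v$ and $b(S_\theta)=g(Y)+g(Z)$. That
lemma then gives
\[
\Psi'(\theta)=\sum_{c\in\cE_\theta}b(c)-g(Y)-g(Z)
\le\sum_{c\in\cE_\theta}g(c)-g(S_\theta).
\]
Integrating over $\R$ proves the claim.
\end{proof}

A \emph{separation} is a pair $(A,B)$ with $A\cup B=V$ such that every edge lies
within $A$ or within $B$.

\begin{lemma}\label{lem:chain}
For distinct big edges $e,e'$ there are separations $(A_i,B_i)_{i=1}^r$, with
$e\subseteq A_1\subseteq\dots\subseteq A_r$ and $e'\subseteq B_i$ for all $i$,
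that have the following property. If $g$ is a polymatroid with
$g(c)\le\log M_c$ for every known cell $c$, then $g(A_i\cap B_i)\le s$ for some
$i$.
\end{lemma}
\begin{proof}
Any $(e,e')$-flow with $f(c)\le\log M_c$ on the known cells has value at most
$s$. Otherwise we could scale it to a value just above $s$. It would then
respect the big edges too, contradicting $\Phi(M)\le D$. By linear programming
duality there are weights $w_c\ge0$, supported on the known cells, such that
$\sum_cw_c\log M_c\le s$ and every $(e,e')$-path meets cells of total weight at
least $1$.

For each edge $uv$, give the step from $u$ to $v$ length $w(u)-w_{uv}\ge0$. Let
$\alpha_v$ be the distance from $e$ to $v$, and let $\beta_v=\alpha_v+w(v)$. Then
\begin{equation}\label{eq:step}
\alpha_v\le\beta_u-w_{uv}\quad\text{for all adjacent }u,v.
\end{equation}
Also $\alpha_v\le\beta_v-w_{uv}$, so the intervals $I_v=[\alpha_v,\beta_v)$
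satisfy the hypothesis of Lemma~\ref{lem:interval}. If $v\in e'$ and
$P=(v_0,\dots,v_t=v)$ is a shortest path from $e$, then
\[
\beta_v=\sum_{i\le t}w(v_i)-\sum_{i<t}w_{v_iv_{i+1}}
\ge\sum_{c:\,c\cap P\ne\emptyset}w_c\ge1,
\]
because the first sum counts every cell meeting $P$, and counts the edges of $P$
twice.

For $\theta\in[0,1)$ let $A_\theta=\{v:\alpha_v\le\theta\}$ and
$B_\theta=\{v:\beta_v>\theta\}$. If $u\notin B_\theta$, then $u$ and all its
neighbors lie in $A_\theta$ by \eqref{eq:step}, so this is a separation. We have
$e\subseteq A_\theta$, $e'\subseteq B_\theta$ and
$A_\theta\cap B_\theta=S_\theta$, and $A_\theta$ grows with $\theta$. List the
distinct separations in order of $\theta$. By Lemma~\ref{lem:interval},
$\int_0^1g(S_\theta)\,d\theta\le\sum_cw_c\log M_c\le s$, so one of them has
$g(S_\theta)\le s$.
\end{proof}

\subsection{Analysis of the Algorithm}
Let $\psi$ be a tensor of unit Euclidean norm with legs $Q$. For $X\subseteq Q$,
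flatten $\psi$ into a matrix $U$ whose rows are indexed by the legs in $X$ and
whose columns are indexed by the other legs. Let $\rho_X=UU^\top$. Its
eigenvalues form a probability distribution, whose entropy we call $\kappa(X)$.
Clearly $\kappa(X)=\kappa(Q\setminus X)$. Strong subadditivity of von Neumann
entropy~\cite{LR73} states that
\[
\kappa(X\cap Y)+\kappa(X\cup Y)\le\kappa(X)+\kappa(Y).
\]

\begin{lemma}\label{lem:pair}
Let $\psi$ be a unit network tensor with legs $Q$, and let $e,e'\in Q$ be
distinct. Some $X\subseteq Q$ with $e\in X$ and $e'\notin X$ has
$\kappa(X)\le s$.
\end{lemma}
\begin{proof}
Take the separations of Lemma~\ref{lem:chain}, and let $S_i=A_i\cap B_i$. Let
$E_i$ be the set of edges within $A_i$, other than $e'$. Every edge outside
$E_i$ lies within $B_i$. The sets $X_i=E_i\cap Q$ are increasing, contain $e$,
and omit $e'$.

Expanding \eqref{eq:net} writes $\psi^{\otimes\ell}$ as a sum over sequences
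$\jb$ of $\ell$ tuples. We regard the $\ell$ copies of each leg as a single leg.
Let $g_\jb$ be the entropy function of a uniformly random member of the sequence
$\jb$. If the term of $\jb$ is nonzero, then $g_\jb(c)\le\log M_c$ on every known
cell, and so $g_\jb(S_i)\le s$ for some $i$. Therefore
$\psi^{\otimes\ell}=\sum_{i=1}^r\xi_i$, where $\xi_i$ is the sum of the terms
for which $i$ is the first such index.

Since $S_1,\dots,S_i\subseteq A_i$, whether $i$ is the first such index depends
only on the restriction of $\jb$ to $A_i$. So do the factors of the edges in
$E_i$, while the other factors depend only on the restriction to $B_i$. Once the
restriction to $S_i$ is fixed, the sum defining $\xi_i$ is therefore a tensor on
$X_i$ times a tensor on $Q\setminus X_i$. By the method of
types~\cite[Chapter 11]{CT06}, at most
\[
\Delta=(\ell+1)^{n^k}2^{s\ell}
\]
restrictions to $S_i$ have empirical entropy at most $s$. Hence the flattening
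of $\xi_i$ at $X_i$ has rank at most $\Delta$.

Define orthogonal projectors $\Pi_1,\dots,\Pi_r$ in turn, with $\Pi_i$ acting on
the legs $X_i$. It projects onto the column space of
$(I-\Pi_{i-1})\cdots(I-\Pi_1)\xi_i$, flattened at $X_i$. The earlier projectors
act within $X_i$, so $\Pi_i$ has rank at most $\Delta$. The product
$(I-\Pi_r)\cdots(I-\Pi_1)$ annihilates every $\xi_i$. Telescoping gives
\[
\psi^{\otimes\ell}=\sum_{i=1}^r(I-\Pi_r)\cdots(I-\Pi_{i+1})\Pi_i\,\psi^{\otimes\ell},
\qquad\text{so}\qquad
1\le\sum_{i=1}^r\|\Pi_i\psi^{\otimes\ell}\|.
\]
Now $\|\Pi_i\psi^{\otimes\ell}\|^2$ is at most the sum of the $\Delta$ largest
eigenvalues of $\rho_{X_i}^{\otimes\ell}$. If $\kappa(X_i)>s$, this sum tends to
$0$ as $\ell\to\infty$ with $n$ fixed, by the law of large numbers. So
$\kappa(X_i)\le s$ for some $i$.
\end{proof}

\begin{lemma}\label{lem:leaf}
Every unit network tensor with legs $Q\ne\emptyset$ has a leg $e$ with
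$\kappa(\{e\})\le s$.
\end{lemma}
\begin{proof}
If $|Q|=1$ then $\kappa(Q)=0$. Otherwise we use the uncrossing argument of
Gomory and Hu~\cite{GH61}. A \emph{minimum cut} for a pair of legs is a set that
minimizes $\kappa$ among those containing exactly one of them. Among all minimum
cuts for all pairs take a smallest one, $X$, say for $e\in X$ and $e'\notin X$.

Suppose $X$ contains another leg $e''$. Let $Y$ be a minimum cut for $e,e''$.
Complementing if necessary, assume $e'\notin Y$. Then $X\cup Y$ contains $e$ and
not $e'$, so $\kappa(X\cup Y)\ge\kappa(X)$, and hence
$\kappa(X\cap Y)\le\kappa(Y)$. Thus $X\cap Y$ is a minimum cut for $e,e''$ and is
smaller than $X$, a contradiction. So $X=\{e\}$, and $\kappa(X)\le s$ by
Lemma~\ref{lem:pair}.
\end{proof}

A CountSketch matrix~\cite{CCF02} with $d$ rows has one entry $\pm1$ in each
column, with pairwise independent rows and, independently, four-wise independent
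signs. Such a matrix $\Gamma$ has an $O(\log n)$-bit seed. It satisfies
$\E[\Gamma^\top\Gamma]=I$ and
$\operatorname{Var}\langle\Gamma a,\Gamma a'\rangle\le(2/d)\|a\|^2\|a'\|^2$.
We fix $d$ to be the least power of two with $d\ge16D/\delta$.

\begin{lemma}\label{lem:step}
For every network tensor $\psi$ with legs $Q\ne\emptyset$ there are a leg $e$, a
CountSketch matrix $\Gamma$, and a matrix $W$ with $O(\log n)$-bit dyadic entries
in $[-1,1]$, such that applying $I-W\Gamma^\top\Gamma$ to leg $e$ multiplies
$\|\psi\|^2$ by at most $1-\delta/4$. If the entries of $\psi$ are dyadic
rationals of $\polylog n$ bits, these can be found in $\polylog n$ working space.
\end{lemma}
\begin{proof}
If $\psi=0$ take $W=0$. Otherwise normalize $\psi$ and take $e$ from
Lemma~\ref{lem:leaf}. Let $U$ be the flattening at $e$, let $\rho=UU^\top$, and
let $\gamma=1/(2D)$. The eigenvalues $\lambda$ of $\rho$ satisfy
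$\sum\lambda\log(1/\lambda)\le s$. By Markov's inequality, those that are at
least $\gamma=2^{-s-1}$ sum to at least $\delta$. For
$W=\rho(\rho+\gamma I)^{-1}$ we get
\[
\|(I-W)U\|_F^2=\sum\lambda\Big(\frac{\gamma}{\lambda+\gamma}\Big)^2\le1-\frac{3\delta}4,
\qquad
\|W\|_F^2\le\operatorname{tr}W\le2D.
\]
Over a random $\Gamma$, therefore,
\[
\E\|(I-W\Gamma^\top\Gamma)U\|_F^2
\le\|(I-W)U\|_F^2+\frac2d\|W\|_F^2\le1-\frac\delta2 .
\]
Fix a seed that achieves this. As $\Gamma^\top\Gamma$ has operator norm at most
$n^2$, rounding $W$ to $O(\log n)$ bits adds at most $\delta/4$.

To find the objects, try all legs and seeds and take the first that works. Only
rational arithmetic and matrix inversion on inputs of size $n^{O(1)}$ are
needed, since $\rho$ is rational. These are in uniform NC~\cite{Csa76}, and so in
polylogarithmic space~\cite{Bor77}.
\end{proof}

We can now analyze Algorithm~\ref{alg:exact}.
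\thmexact*
\begin{proof}
The recursion uses $|\cB|$ passes. The initial pass is needed only if
$|\cB|<|E|$, so there are at most $|E|$ passes. There are at most $(L+1)^{|E|}$
calls.

The transpose of $W_i\Gamma_i^\top\Gamma_i$ maps $a_{e_i}$ to
$\Gamma_i^\top z_i$. So within any call,
\[
\Big\langle\psi,\bigotimes_{e\in Q}a_e\Big\rangle
=\sum_{i=1}^L\Big\langle\psi_i',\bigotimes_{e\in Q\setminus\{e_i\}}a_e\Big\rangle
+\Big\langle\psi_{L+1},\bigotimes_{e\in Q}a_e\Big\rangle,
\]
and the only error made by the call is to drop the last term. Every tensor has
norm $n^{O(1)}$, with an exponent independent of $L$. Indeed this holds for
$\psi^*$, the norms of the $\psi_i$ do not increase within a call, and each of
the at most $|E|$ contractions is with a vector of norm $n^{O(1)}$. The dropped
term is thus at most $(1-\delta/4)^{L/2}n^{O(1)}$. Since
$\delta=\Omega(1/\log n)$, a large enough $L=O(\log^2n)$ makes the total error
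less than $1/2$.

We store the small relations and the vectors $z_i$. Each $z_i$ is a linear
function of the stream, with $O(D\log n)$ entries of $O(\log n)$ bits. Every
tensor or matrix used is obtained from the stored data by composing
$O(L)$ maps, each computable in polylogarithmic space. Each map adds $O(\log n)$
bits to the entries of the tensor. By the usual composition of space-bounded
computations, any entry can be recomputed in $\polylog n$ space.
\end{proof}

\begin{remark}\label{rem:clique}
If $H$ is a clique, three passes and polynomial time suffice. After the first
pass, let $J$ be the set of tuples that satisfy the known cells. For each pair
$e,e'$ of big edges, greedily choose a maximal $J_{e,e'}\subseteq J$ whose
members differ pairwise both on $e$ and on $e'$. In a clique, each separator of
Lemma~\ref{lem:chain} contains $e$ or $e'$. Applying that lemma to the uniform
distribution on $J_{e,e'}$ gives $|J_{e,e'}|\le D$. In the second pass, record
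whether $j_e\in R_e$ and whether $j_{e'}\in R_{e'}$ for each $j\in J_{e,e'}$. By
maximality, each tuple of $J$ now has at most one pair of unknown status. Tuples
with none can be counted directly. The rest are counted in the third pass, as
their unknown pair is inserted or deleted.
\end{remark}

\section{The Subgraph Counting Algorithm}
Let $\cK\subseteq[n]^k$ be the set of injective tuples that map edges of $H$ to
edges of $G$ and, in the labelled problem, respect labels. Then $|\cK|$ is $N$
in the labelled problem and $|\mathrm{Aut}(H)|\cdot N$ otherwise. So it is
enough to estimate $|\cK|$.

\subsection{Description of the Algorithm}
Let $\eta=\varepsilon/(2k)$, let $q=\Theta(\log n)$ be a large enough even
integer, and let $K=\lceil54q/\eta^2\rceil$ and $b=\lceil\log(2Kn)\rceil$. For
each $v\in[k]$ independently, choose a $q$-wise independent function $h_v$ on
$[n]\times[2K]$ with values uniform in $\{1,\dots,2^b\}/2^b$. Put
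$\bar h_v(a)=\min_rh_v(a,r)$.

For $\cL\subseteq[n]^k$ we define an estimator $Z_\cL$ on prefixes of tuples. On
a full tuple, $Z_\cL(j)$ is $1$ if $j\in\cL$ and $0$ otherwise. For a prefix $\pi$
of length $v-1$,
\[
Z_\cL(\pi)=\tfrac12\cdot\Big(\text{the $K$th largest of }
Z_\cL(\pi a)/h_v(a,r)\text{ over }(a,r)\in[n]\times[2K]\Big).
\]
This is monotone in $\cL$, and is zero except on prefixes of members of $\cL$.

Let $\Lambda=(Kb)^{O(1)}$ be a large enough power of two. Choose
$O(\Lambda^k\log n)$ independent colorings $\chi:[n]\to[4\Lambda]$, each
$(k+1)$-wise independent, as in color coding~\cite{AYZ95}. For an integer vector
$x$, define the bounds
\[
M^x_v=\Lambda n2^{-x_v},\qquad M^x_{uv}=\Lambda m2^{-x_u-x_v}.
\]

\begin{algorithm}[H]
\caption{Subgraph Counting Algorithm}\label{alg:approx}
\begin{algorithmic}[1]
\State $\cL\gets\emptyset$
\For{each coloring $\chi$ and each $x\in\{0,\dots,b\}^k$ with $\sum_vx_v\ge\log T-1$, in parallel}
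\State Skip $x$ if some $M_c^x<1$
\State $D_v\gets\{a:\bar h_v(a)\le2^{-x_v},\ \chi(a)=v\}$, keeping only label $v$ if there are labels
\State $R_{uv}\gets$ the pairs in $D_u\times D_v$ that are adjacent in $G$
\State Count the join by Theorem~\ref{thm:exact}, with bounds $M^x$
\State For each $v$ and $i$, also count it with $D_v$ restricted to names whose $i$th bit is $1$
\State If no bound failed and the join has one tuple, read off its bits and add it to $\cL$
\EndFor
\State \textbf{return} $Z_\cL(\emptyset)$
\end{algorithmic}
\end{algorithm}

The domains are disjoint and the counts are exact, so $\cL\subseteq\cK$ always.

\subsection{Analysis of the Algorithm}
\begin{lemma}\label{lem:est}
With probability at least $0.9$, $Z_\cK(\emptyset)\in(1\pm\varepsilon)|\cK|$.
\end{lemma}
\begin{proof}
Fix a prefix $\pi$ of length $v-1$ and condition on $h_{v+1},\dots,h_k$. Let
$w=\sum_aZ_\cK(\pi a)$. We claim that $Z_\cK(\pi)\in(1\pm\eta)w$ with high
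probability. This is clear if $w=0$. Otherwise, for $y=2(1\pm\eta)w$, let $X$
count the pairs $(a,r)$ with $h_v(a,r)\le Z_\cK(\pi a)/y$. Its mean $\mu$ is
within $1$ of $K/(1\pm\eta)$. The claim holds if, for both signs, $X$ is within
$\eta K/3$ of its mean.

For sums of $q$-wise independent indicators, with $q\ge4$ even,
$\Pr[|X-\mu|\ge A]\le8((q\mu+q^2)/A^2)^{q/2}$~\cite{BR94}. Here $\mu\le2K$ and
$A=\eta K/3$, so the bound is at most $8\cdot2^{-q/2}$. Take a union bound over
all prefixes, and multiply the errors of the $k$ levels.
\end{proof}

\begin{lemma}\label{lem:cert}
Let $z=Z_\cK(\emptyset)>0$. If $\cL\subseteq\cK$ contains every $j\in\cK$ with
$\prod_v\bar h_v(j_v)\le2^{-k}/z$, then $Z_\cL(\emptyset)=z$.
\end{lemma}
\begin{proof}
We show by downward induction on the length $i$ of $\pi$ that
\[
Z_\cK(\pi)\ge y\ge z\,2^i\prod_{v\le i}\bar h_v(\pi_v)
\quad\text{implies}\quad Z_\cL(\pi)\ge y.
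\]
For $i=k$ this is the hypothesis on $\cL$. For $i<k$, there are $K$ pairs $(a,r)$
with $Z_\cK(\pi a)\ge2y\,h_{i+1}(a,r)$. By induction the same inequalities hold
for $Z_\cL$, so $Z_\cL(\pi)\ge y$. Now take $i=0$ and $y=z$, and use
monotonicity.
\end{proof}

\begin{lemma}\label{lem:lip}
If \eqref{eq:lp} is feasible for two triples $(n,m,T)$ whose entries differ by
factors of at most $\lambda$, then the two values of $\Phi_H$ differ by a factor
of at most $\lambda^{O(1)}$.
\end{lemma}
\begin{proof}
Feasibility does not depend on $e,e'$, as we may take $f=0$. For fixed $e,e'$,
duality expresses the optimum at any feasible triple as the minimum of finitely
many linear functions of $(\log n,\log m,\log T)$. There is one for each vertex
of the dual polyhedron, which depends only on $H,e,e'$.
\end{proof}

\thmupper*
\begin{proof}
Algorithm~\ref{alg:approx} runs $(\varepsilon^{-1}\log n)^{O(1)}$ exact counts in
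parallel. A flow that respects $M^x$, together with $x$, satisfies \eqref{eq:lp}
for $(\Lambda n,\Lambda m,T/2)$. By Lemma~\ref{lem:lip},
$\Phi(M^x)\le\Lambda^{O(1)}\Phi_H(n,m,T)$, which gives the space bound.

Assume the event of Lemma~\ref{lem:est}. Since $\cL\subseteq\cK$, the output is
at most $(1+\varepsilon)|\cK|$. Suppose now that $|\cK|\ge T$. We show that $\cL$
satisfies the hypothesis of Lemma~\ref{lem:cert}.

Consider the instance for $x$ before the coloring is applied, and let $\cK^x$ be
the members of $\cK$ that survive in it. A vertex survives in role $v$ with
probability at most $2K2^{-x_v}$, independently for different $v$. We apply
Markov's inequality and a union bound over the $(b+1)^k$ vectors $x$. With
probability at least $0.9$, for every $x$, all the bounds $M^x$ hold and
\[
|\cK^x|\le\Lambda|\cK|\,2^{-\sum_vx_v}.
\]

Let $j$ be a tuple required by Lemma~\ref{lem:cert}, and put
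$x_v=\lfloor\log(1/\bar h_v(j_v))\rfloor$. Since $z\ge|\cK|/2$, we have
$\sum_vx_v\ge\log|\cK|-1$. So $j\in\cK^x$ and $|\cK^x|\le2\Lambda$. This $x$ is in
the range of the loop, and it is not skipped, since its bounds hold for a
nonempty instance.

A coloring has $\chi(j_v)=v$ for all $v$ with probability $(4\Lambda)^{-k}$. Given
this, any other $j'\in\cK^x$ survives the coloring with probability at most
$1/(4\Lambda)$. To see this, take $v$ with $j'_v\ne j_v$: the color of $j'_v$ is
either uniform or already known to be wrong. So each coloring isolates $j$ with
probability at least $(4\Lambda)^{-k}/2$. With probability at least $0.9$, every
required tuple is isolated by some coloring and added to $\cL$. The three events
hold together with probability at least $0.7$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}
In set disjointness, Alice and Bob hold subsets of a universe $\mathcal U$ and
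must decide whether they intersect. Randomized protocols need
$\Omega(|\mathcal U|)$ bits, with any number of rounds~\cite{KS92,Raz92}.

\thmlower*
\begin{proof}
Let $C_0=4k^2$ and $C=C_0^k$. Subtracting $\log C_0$ from each $x_v$, stopping at
zero, shows that $T_{\max}(n/C_0,m/C_0)\ge T_{\max}(n,m)/C\ge T$. Take an optimal
solution $(e,e',f,x)$ of \eqref{eq:lp} for $(n/C_0,m/C_0,T)$. By
Lemma~\ref{lem:lip}, $2^{|f|}=\Omega(\Phi_H(n,m,T))$. Put
$q_P=\lfloor2^{f_P}\rfloor$ and $d_v=\lceil2^{x_v}\rceil$. Let
$\mathcal U=\prod_P[q_P]$, so that $|\mathcal U|=\Omega(2^{|f|})$.

The vertices of $G$ with label $v$ are the elements of
$[d_v]\times\prod_{P\ni v}[q_P]$. For $uv\in E$, call a vertex of label $u$ and
one of label $v$ \emph{compatible} if they agree in every coordinate $P$ that
they share. There are at most $2\cdot2^{x_v+f(v)}\le2n/C_0$ vertices of label
$v$, and at most $4\cdot2^{x_u+x_v+f(uv)}\le4m/C_0$ compatible pairs for $uv$. So
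there are at most $n$ vertices and $m$ compatible pairs in all.

Every path meets both $e$ and $e'$, so a compatible pair for either of them
spells out an element of $\mathcal U$. Alice inserts the pairs for $e$ that spell
an element of her set. Bob does the same for $e'$, and also inserts all
compatible pairs for the other edges of $H$.

In a labelled copy, consecutive vertices along $P$ agree in coordinate $P$. Hence
its pairs for $e$ and $e'$ spell the same element, and the sets intersect.
Conversely, a common element gives $\prod_vd_v\ge T$ labelled copies. A $p$-pass
algorithm with $S$ bits thus solves disjointness with $O(pS)$ bits.

Finally, the labels form a homomorphism from $G$ to $H$. If $H$ is a core, its
composition with any embedding of $H$ in $G$ is an automorphism. So every
ordinary copy is a labelled copy.
\end{proof}

Taking $d_v=1$ and a flow that respects $M$, the same construction shows that
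Theorem~\ref{thm:exact} is optimal.

\section{Cliques and Odd Cycles}
\corclique*
\begin{proof}
Take logarithms to base $m$, and write $t=\log_mT$ and $s=|f|$. We must show that
$s$ is achievable if and only if
\[
s\le1,\qquad t+s\le k/2,\qquad t+2s\le(k+1)/2.
\]

For necessity, $s=f(e)\le1$. Suppose $w$ is a fractional edge cover of $H$ such
that every $(e,e')$-path meets edges of total weight at least $\lambda$. Summing
the edge constraints of \eqref{eq:lp} with weights $w$ gives
$t+\lambda s\le\sum w$. Weight $1/2$ on a Hamilton cycle gives $t+s\le k/2$.

For the last inequality put weight $1$ on each of $e$ and $e'$, so that
$\lambda=2$. It is enough to cover the remaining $k-3$ or $k-4$ vertices with
weight $(k-3)/2$. In an odd cycle they form paths, at most one of which has an
odd number of vertices, and none if $k-3$ remain. In a clique, $r\ne1$ vertices
can be covered with weight $r/2$, and one vertex with weight $1$. This handles
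every case except $K_4$ on $\{a,b,c,d\}$ with $e=ab$ and $e'=ac$. There, put
$3/4$ on $ab$ and $ac$, $1/2$ on $ad$, and $1/4$ on $bd$ and $cd$. This is a cover
of weight $5/2$. Every path contains $a$ or both of $b,c$, so again $\lambda=2$.

For sufficiency take $e=ab$ and $e'=ac$, and let $x_v=1/2$ unless stated
otherwise. If $s\le1/2$, put flow $s$ on the path $(a)$ and set $x_a=1/2-s$. Then
$\sum_vx_v=k/2-s$. If $1/2\le s\le1$, set $x_a=0$ and $x_b=x_c=1-s$, so that
$\sum_vx_v=(k+1)/2-2s$. In a cycle, put flow $s$ on $(a)$. In a clique, put flow
$1/2$ on $(a)$ and $s-1/2$ on $(b,c)$. In each case the edge constraints hold. The
quantity $x_v+f(v)$ is at most $1$ in the cycle and at most $1/2$ in the clique.
\end{proof}

\section{Conclusion}
In terms of $n$, $m$ and $T$, the constant-pass space complexity of counting any
labelled pattern, or any core, is given by the program \eqref{eq:lp}. Up to
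polylogarithmic factors, deletions do not increase it, and passes beyond $|E|$
do not decrease it.

Ordinary copies of non-cores remain open. There the hard instance can contain
copies that ignore the labels, and~\cite{LNP26} shows that an algorithm can
exploit them. It is also open whether Lemma~\ref{lem:interval} has a lossless
analogue for relations of higher arity, and whether our space bound can be met
in polynomial time for every $H$. Finally, we have not optimized the dependence
on $\varepsilon$ or the number of passes. A one-pass characterization for general
patterns, with overlap parameters as in~\cite{JK21}, would be of particular
interest.

\end{document}
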